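\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\AA{\mathbb{A}}\def\FF{\mathbb{F}}\def\GG{\mathbb{G}}
\def\PP{\mathbb{P}}\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}\def\cP{\mathcal{P}}
\def\cV{\mathcal{V}}\def\fF{\mathfrak{F}}\def\fK{\mathfrak{K}}
\def\Spec{\operatorname{Spec}}\def\Spf{\operatorname{Spf}}
\def\Aut{\operatorname{Aut}}\def\B{\mathrm{B}}
\def\sm{\mathrm{sm}}\def\nod{\mathrm{nod}}\def\st{\mathrm{st}}

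\begin{document}
\title{The Batyrev--Manin conjecture for $\B S_n$ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count $S_n$-extensions of degree $n$ of a global function field by discriminant. The constant field is assumed to be large in terms of $n$ and the genus, but its characteristic is arbitrary. We obtain an asymptotic formula with a positive leading constant and a power-saving error term. Over such fields, this proves the conjecture of Darda and Yasuda for the wild stacks $\B S_n$ and the discriminant height. The main ingredient is a vanishing theorem, in a linear range of degrees, for the cohomology of spaces of nodal covers. We prove it directly in positive characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Malle's conjecture \cite{Mal} predicts how many extensions of a global field have a given Galois group and bounded discriminant. In its central case, it says that the number of $S_n$-extensions of degree $n$ with discriminant at most $B$ grows linearly in $B$. Darda and Yasuda \cite{DY} proposed a Batyrev--Manin conjecture for DM stacks in characteristic $p$. For classifying stacks, it extends Malle's prediction to groups of order divisible by $p$. For $S_n$, it says that wild ramification does not disturb the linear growth. We prove this when the constant field is large.

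Let $F$ be a global function field. We denote by $\fF_h$ the set of isomorphism classes of separable field extensions $L/F$ of degree $n$ whose Galois closure has group $S_n$ and whose discriminant has degree $2h$. (The degree of a discriminant is always even.)

\begin{thm}\label{thm:main}
Let $n\ge3$ and $g\ge0$. There exist $q_0$ and $\eta>0$, depending only on $n$ and $g$, with the following property. If $F$ has genus $g$ and constant field $\FF_q$ with $q\ge q_0$, then there is a constant $\Theta=\Theta(F,n)>0$ such that
\[
\#\fF_h=\Theta q^{2h}+O(q^{(2-\eta)h})\quad(h\to\infty).
\]
\end{thm}

There is no hypothesis on the characteristic. In particular, $p=2$ is allowed.

\begin{cor}\label{cor:DY}
For such $F$, \cite[Conjecture 1.1]{DY} holds for $\B S_n$ and the height given by the discriminant of the associated \'etale algebra of degree $n$.
\end{cor}

For $n\le5$ and $p\ne2$, asymptotic formulas follow from explicit parametrizations \cite{DW,BSW}. For larger $n$, the known results come from the topology of Hurwitz spaces, following Ellenberg--Venkatesh--Westerland \cite{EVW}. Ellenberg--Tran--Westerland \cite{ETW} proved an upper bound. The closest result to ours is due to Landesman--Levy \cite{LL1,LL2}. They obtained the asymptotic formula, with its constant, for $F=\FF_q(t)$ when $q$ is large and \emph{prime to $n!$}. See also \cite{Sa,Ma2}. Work on wild groups has concentrated on abelian groups \cite{La,DY2,Gu} and on $p$-groups of class two \cite{GS}. As far as we know, the order of magnitude of $\#\fF_h$ was not known in any case with $n\ge6$ and $p\le n$.

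When $p\le n$, wild branch points have moduli and separable covers can degenerate to inseparable ones. This prevents the usual comparison with characteristic zero. Our substitute for homological stability is the following result, which we state here for covers of the line.

\begin{thm}[A case of Theorem \ref{thm:van}]\label{thm:van-intro}
Let $\Sigma\subset\PP^1(\overline{\FF}_p)$ be a finite set of at least two points. Let $\cN$ be the space of connected simply nodal covers of $\PP^1$ of degree $n$ and discriminant degree $m$, trivialized over $\Sigma$. Let $j\colon\cN^\sm\to\cN$ be the inclusion of the smooth covers. Then
\[
H^i(\cN,j_!\QQ_\ell)=0\quad\text{for }i<\frac{m}{4n}-\frac12.
\]
\end{thm}

These groups play the role of the arc complex in \cite{EVW}. For $i=0$, the theorem says that every component of the Hurwitz space has a nodal degeneration. Degeneration results of this kind underlie the characteristic-free irreducibility theorems of Christ--He--Tyomkin \cite{CHT}. A different method for obtaining linear vanishing ranges is due to Ma \cite{Ma1}.

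The proof has three parts.
\begin{enumerate}
\item In Section \ref{sec:cone}, we place the space of covers in an affine cone that contains no inseparable cover. We stratify the cone by the degeneration over $0\in\PP^1$ and show that the strata are affine. We use Keel's semiampleness theorem \cite{Keel}, together with the observation, familiar from \cite{Lo}, that the leading coefficient of a function trivializes a power of a cotangent line.
\item In Sections \ref{sec:adm} and \ref{sec:van}, we show that passing through $2n$ strata gains half a cohomological degree. The key step sorts a chain of degenerations, in the spirit of the L\"uroth--Clebsch normal form for tuples of transpositions.
\item Theorem \ref{thm:van} yields cancellation in a weighted count of fields. In Section \ref{sec:count}, we remove the weights by using the uniformity in $\Sigma$.
\end{enumerate}

Several questions remain. We do not identify $\Theta$ with the Euler product predicted by Bhargava \cite{Bh}. We do not make $q_0$ explicit, and we say nothing about small $q$ or about other groups.

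\subsection*{Notation}
We fix a finite field $k=\FF_q$ of characteristic $p$ and a prime $\ell\ne p$. In Sections \ref{sec:nodal} to \ref{sec:van}, we work over $\overline k$. Functors on \'etale sheaves are derived. For a point $w$ of a variety, $\dim w$ is the dimension of its closure, and $i_w^!$ is the costalk at a geometric point over $w$. A \emph{cover} of a smooth curve is a finite, flat and generically \'etale morphism to it.

\section{Simply nodal covers}\label{sec:nodal}

\begin{defn}
A cover $Y\to\PP^1$ is \emph{simply nodal} if its discriminant has order exactly two at the image of every singular point of $Y$. Equivalently, the normalization is \'etale over each such point, and $Y$ is obtained there by identifying two points of the fiber. We then say that the fiber has a \emph{simple node}.
\end{defn}

Fix $n\ge2$, a smooth projective connected curve $C$, and a cover $\xi\colon C\to\PP^1$ of discriminant degree $m_C$. Put $\nu:=n\deg\xi$. Let $\Sigma\subset\PP^1$ be a finite set of at least two points over which $\xi$ is \'etale.

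\begin{defn}
Let $\cN=\cN(m,\Sigma)$ be the moduli space of connected covers $Y\to C$ of degree $n$ and discriminant degree $m$, trivialized over $\xi^{-1}(\Sigma)$, such that $Y\to\PP^1$ is simply nodal. Let $j\colon\cN^\sm\to\cN$ be the locus where $Y$ is smooth. We denote the discriminant degree of $Y\to\PP^1$ by $M:=m+nm_C$.
\end{defn}

These objects have no automorphisms, so $\cN$ is an algebraic space. The cotangent complex of $Y\to C$ is perfect of amplitude $[-1,0]$ and is acyclic outside finitely many points. Hence deformations are unobstructed and are products of local deformations. The tangent space has dimension $m$, the degree of the different. Thus $\cN$ is smooth of dimension $m$, and $\cN\setminus\cN^\sm$ is a normal crossing divisor with one branch for each node. The same applies to disconnected covers.

\begin{thm}\label{thm:van}
For $i<M/(4\nu)-(M-m+1)/2$, we have $H^i(\cN,j_!\FF_\ell)=0$, and hence $H^i(\cN,j_!\QQ_\ell)=0$.
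\end{thm}

The proof will be completed in Section \ref{sec:van}.

\section{An affine cone of covers}\label{sec:cone}

\subsection{Construction}
We use the stacks of pointed stable maps to $\PP^1$, which are proper in every characteristic \cite{AO}. For coherence, formal functions and the existence theorem on proper stacks, see \cite{Ol}.

\begin{thm}[{\cite[Theorem 0.4]{Keel}}]\label{thm:keel}
In positive characteristic, the cotangent line bundle at a marked point is semiample on the moduli stack of stable pointed curves. It has positive degree on every complete non-isotrivial one-parameter family with smooth generic member.
\end{thm}

\begin{lem}\label{lem:proper}
Let $T$ be a reduced proper stack carrying a family of nonconstant stable maps $f\colon(Y,y_1,y_2,\dots)\to\PP^1$. Suppose that at each generic point of $T$, the set $f^{-1}\{0,\infty\}$ consists exactly of the marks, with a fixed value and a fixed ramification index $e_i$ at $y_i$.
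\begin{enumerate}
\item For every member, each connected component of $f^{-1}\{0,\infty\}$ contains a mark.
\item Let $I=\{\infty\}$ or $\{0,\infty\}$. The locus $T_I$ where no component of $Y$ is contracted to a point of $I$ is open, and it is proper over an affine scheme of finite type.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Restrict to a trait through a generic point of $T$, and apply the going-down theorem to the Stein factorization of $f$.

(2) Let $\cL_i$ be the cotangent line at $y_i$. Let $s_i\in H^0(T,\cL_i^{e_i})$ be the coefficient of order $e_i$ of $f$ or $1/f$ at $y_i$. Suppose that the component containing $y_i$ is not contracted. Then the ramification index at $y_i$ is still $e_i$, since no other zero or pole of the generic member specializes to $y_i$. So $s_i$ vanishes exactly where $y_i$ lies on a contracted component. By (1), $T_I$ is the locus where $s_i\ne0$ for all marks over $I$.

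If $Y$ has genus zero and two marks, no component is contracted, and we are done. Otherwise, let $\st$ be the stabilization morphism to the moduli of pointed curves. There is a natural map $\st^*\cL_i\to\cL_i$. We claim that it is an isomorphism where $s_i=0$.

Let $\Gamma\ni y_i$ be the contracted component, lying over $0$ say. Stabilization can remove $\Gamma$ only if there is an unmarked subcurve of genus zero meeting the rest of $Y$ in a single point of $\Gamma$. Since $f$ is stable, it is nonconstant on this subcurve. The subcurve then contains a connected component of $f^{-1}(\infty)$, which contradicts (1). This proves the claim.

By Theorem \ref{thm:keel}, some power $\st^*\cL_i^{e_iN}$ is generated by sections $\sigma_\alpha$. By the claim, $s_i^N$ and the $\sigma_\alpha$ generate $\cL_i^{e_iN}$. Therefore the functions $\sigma_\alpha/s_i^N$ define a proper morphism from $\{s_i\ne0\}$ to an affine space. Take the product over the marks above $I$.
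\end{proof}

Let $\cH$ be the space of smooth connected covers of $\PP^1$ of degree $\nu$ and discriminant degree $M$, \'etale over $0$ and $\infty$, with the $2\nu$ points of these two fibers marked. Let $\overline\cK$ be its reduced closure in the stack of stable maps. Let $\cK:=\overline\cK_{\{\infty\}}$. The maps in $\cK$ are \'etale over $\infty$, so they are separable on every non-contracted component.

\begin{defn}
We put $X:=\Spec\Gamma(\cK,\cO)$. The \emph{principal part} of a map $f\in\cK$ is the normalization $Y'$ of the union of its non-contracted components, together with the map $Y'\to\PP^1$ and the special points (marks and preimages of nodes).
\end{defn}

By Lemma \ref{lem:proper}, $X$ is of finite type, and $\pi\colon\cK\to X$ is proper and surjective with connected fibers.

\begin{lem}\label{lem:fibers}
The principal part is constant on each geometric fiber of $\pi$. Only finitely many points of $X$ have a given principal part.
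\end{lem}

\begin{proof}
Let $T\to\cK$ be a morphism from a complete smooth curve. After a finite base change, the family is glued from families of stable maps extending the normalized components of the generic fiber. Let $P$ be a non-contracted such component, with its special points. It has a mark over $\infty$, whose cotangent line is trivial on $T$.

If $P$ is unstable as a pointed curve, it is a line with two special points, mapping isomorphically to $\PP^1$. If $P$ is stable, then $\st^*\cL_i$ has degree at most zero. By Theorem \ref{thm:keel}, $P$ is constant after a further base change. The zeros and poles of $f$ on $P$ are special points. Hence $f=uf_0$, where $f_0$ is a fixed function on $P$ and $u$ is a rational function on $T$. At a pole of $u$, the component $P$ would be contracted to $\infty$. So $u$ is constant.

Conversely, the maps in $\cK$ with a given principal part form a proper substack. Its image in the affine scheme $X$ is finite.
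\end{proof}

In particular, $\pi$ is an open immersion on the locus of simply nodal covers, and $X$ has pure dimension $M$.

\subsection{The depth}
Let $w\in X$, and choose a geometric point $f\colon Y\to\PP^1$ of $\cK$ above it. Put $\delta(w):=\chi(\cO_{Y'})-\chi(\cO_Y)$. A maximal connected contracted curve of arithmetic genus $\gamma$, meeting the rest of $Y$ in $b$ points, contributes $\gamma+b-1$ to $\delta$. A node joining two non-contracted branches contributes $1$. We write
\[
\delta=\delta_0+\delta_1,
\]
where $\delta_0$ is the contribution of the fiber over $0$. By stability, $\delta_1(w)=0$ if and only if $Y$ is smooth over $\PP^1\setminus\{0\}$. Let $r(w)\in\{1,\dots,\nu\}$ be the number of points of $Y'$ over $0$.

\begin{defn}
The \emph{depth} $c(w)$ is the degree of $\omega_Y(\sum y_i)$ on the components contracted to $0$. Thus $c=2\delta_0-r+\nu$ and $0\le c\le M$. We denote by $X_c$ and $X_{\ge c}$ the loci of depth $c$ and of depth at least $c$.
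\end{defn}

Let $Y^\natural$ be the union of the components not contracted to $0$. By Lemma \ref{lem:proper}(1), it is smooth at its $r(w)$ points over $0$. We regard these points as marks.

Let $w'$ be a specialization of $w$, and lift the specialization to a trait in $\cK$. The limit of $Y$ is glued from the stable limit of $Y^\natural$ and a curve contracted to $0$. Let $\Gamma$ be the reduced fiber over $0$ of the limit of $Y^\natural$. Write $\Delta$ for the increment from $w$ to $w'$. Then $\Delta\delta_0=r(w')-\chi(\cO_\Gamma)$. By Lemma \ref{lem:proper}(1), $\Gamma$ has at most $\min\{r(w),r(w')\}$ connected components. Therefore
\begin{equation}\label{eq:spec}
\Delta\delta_0\ge\max\{0,\Delta r\},\qquad\Delta c=2\Delta\delta_0-\Delta r\ge\Delta\delta_0.
\end{equation}
In particular, $X_{\ge c}$ is closed. Moreover, $\Delta c=0$ if and only if $\Gamma$ is finite. In that case, no singular point of $Y^\natural$ specializes into the fiber over $0$. We also have $\Delta\delta\ge0$.

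The group $\GG_m$ acts on $\cK$ and $X$ by $f\mapsto\lambda f$. The functions $\sigma_\alpha/s_i^N$ attached to the marks over $\infty$ have positive weight, and $\cO(X)$ is finite over the algebra they generate. So, as $\lambda\to0$, the action contracts $X$ to finitely many fixed points. We call them \emph{vertices}. At a vertex, every component of the principal part has infinitely many automorphisms, and so it is a line with two special points. Hence vertices have depth $M$.

\begin{prop}\label{prop:affine}
Each $X_c$ is affine, and $\dim X_c\le M-c$.
\end{prop}

\begin{proof}
Consider an irreducible component of $\pi^{-1}(X_c)$ and its closure in $\overline\cK$. Choose a proper integral scheme $T$ mapping onto this closure, over which the family is glued from an extension of the generic $Y^\natural$ and a curve contracted to $0$. The preimage $T^\circ$ of $X_c$ is the locus where the extension of $Y^\natural$ has no component contracted to $0$ or $\infty$. Apply Lemma \ref{lem:proper} to the connected components of $Y^\natural$. It shows that $T^\circ\to\Spec\Gamma(T^\circ,\cO)$ is proper and surjective. Since $T^\circ\to X_c$ is proper, the induced map $\Spec\Gamma(T^\circ,\cO)\to X_c$ is finite. Thus $X_c$ receives a finite surjection from an affine scheme, and it is affine by Chevalley's theorem.

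The set $X_M$ is finite by Lemma \ref{lem:fibers}. For $c<M$, an irreducible component of $X_c$ is $\GG_m$-stable, so its closure contains a vertex. Its boundary is therefore nonempty. Being the complement of an affine open subset, the boundary has codimension one. The dimension bound follows by descending induction on $c$.
\end{proof}

\begin{lem}\label{lem:delta}
Let $W$ be an excellent integral local scheme with a morphism to $X$. Suppose that its generic point $w_0$ has $\delta_1=0$, and that its closed point has $\delta=\delta(w_0)+1$. Then some point of codimension one has $\delta=\delta(w_0)+1$.
\end{lem}

\begin{proof}
By the dimension formula, we may replace $W$ by a localization of a finite cover. So we may assume that the components of $Y'_{w_0}$ are defined over the function field of $W$. Keep only the marks over $\infty$. The components then define a rational map from $W$ to a product of stacks of stable maps. Let $\widetilde W\to W$ be the closure of its graph. The curve at a point of $\widetilde W$ above $w$ is singular if and only if $\delta(w)>\delta(w_0)$.

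Above the closed point, this curve is obtained from a fixed principal part, either by identifying two special points or by attaching a tail of genus one at a special point. So the geometric closed fiber of $\widetilde W$ lies in a finite union of points and copies of $\overline\cM_{1,1}$. If the fiber is finite, choose any point of it and any node. Otherwise, choose a point at which the tail is a nodal cubic, and choose the node of that cubic. In both cases, the smoothing parameter of the node cuts out a divisor that is quasi-finite over $W$ at the chosen point. Its image contains a point of codimension one.
\end{proof}

\subsection{Local structure}

\begin{prop}\label{prop:product}
Let $z\in X$ be a closed point. The formal completion of $\cK$ along $\pi^{-1}(z)$ is a product $\fK_0\times\fK_1$. The universal map is pulled back from $\fK_0$ over a neighborhood of $0\in\PP^1$, and from $\fK_1$ over $\PP^1\setminus\{0\}$. Put $R_i:=\Gamma(\fK_i,\cO)$.
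\begin{enumerate}
\item We have $\widehat\cO_{X,z}=R_0\widehat\otimes R_1$.
\item For $w\in\Spec\widehat\cO_{X,z}$, the depth and the types of the singular fibers specializing to $0$ depend only on the image of $w$ in $\Spec R_0$. The types of the other singular fibers depend only on its image in $\Spec R_1$.
\item There are a cone $X'$ of the same kind, for another value of $M$, and a closed point $z'\in X'$ of depth zero, such that $\widehat\cO_{X',z'}$ is a power series ring over $R_1$, compatibly with the types of singular fibers.
\end{enumerate}
\end{prop}

Here the \emph{type} of a singular fiber records its contribution to $\delta$ and whether it is a simple node.

\begin{proof}
Let $D\subset\PP^1$ consist of $0$ and the points over which the maps in $\pi^{-1}(z)$ are not \'etale. Let $\cK^+\supset\cK$ be the stack of all stable maps that are \'etale over $\infty$ and send the marks to $0$ and $\infty$ as prescribed. Complete $\cK^+$ along the closed locus of maps having the same principal part as $z$ and the same contribution to $\delta$ in each fiber.

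Over $\PP^1\setminus D$, a family in this completion is finite \'etale. It is therefore constant there, and the marks over $\infty$ make the trivialization unique. To give the family is to give an extension of the constant cover across each $a\in D$. Thus the completion is a product indexed by $D$. By descent, the factor at $a$ depends only on the cover over an \'etale neighborhood of $a$.

In each completed local ring of $\cK^+$, the open substack $\cH$ is defined by one open condition on each factor. So its closure $\cK$ is the product of the closures. By Lemma \ref{lem:fibers}, $\pi^{-1}(z)$ is the support of a connected component of this product. We let $\fK_0$ be the factor of that component at $0$, and $\fK_1$ the product of its other factors.

Assertion (1) follows from the theorem on formal functions. The $R_i$ are retracts of $\widehat\cO_{X,z}$, so they are complete Noetherian local rings. By the existence theorem, $\fK_i$ and its family algebraize over $R_i$. Over $\widehat\cO_{X,z}$, the non-\'etale locus of the universal map is the disjoint union of a part specializing to $0$ and the rest. These two parts, with their formal neighborhoods, are pulled back from the two algebraizations. This proves (2).

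For (3), weak approximation and Krasner's lemma give a smooth connected cover of degree $\nu$ that is \'etale over $0$ and $\infty$ and agrees with $Y'$ over \'etale neighborhoods of the points of $D\setminus\{0\}$. Modify it over these points so that it agrees there with a map in $\pi^{-1}(z)$. The resulting stable map is smoothable, since each of its local factors is. Its factor at $0$ is trivial, and its additional branch points contribute power series rings.
\end{proof}

Let $U^\sm\subset U^\nod\subset\Spec R_1$ be the open subsets where the fibers governed by $R_1$ are smooth, respectively have at worst simple nodes. By (3), $U^\sm$ is dense, $U^\nod$ is regular, and $U^\nod\setminus U^\sm$ is a divisor. With $j\colon U^\sm\to U^\nod$ and $\iota\colon U^\nod\to\Spec R_1$ the inclusions, put
\[
\cE_z:=\iota_*j_!\FF_\ell.
\]

\begin{lem}\label{lem:H0}
If $\delta_1(z)=1$, then $H^0(\Spec R_1,\cE_z)=0$.
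\end{lem}

\begin{proof}
It suffices to show that every irreducible component of $\Spec R_1$ contains a cover with a simple node. By Proposition \ref{prop:product}(3), we may assume that $z$ has depth zero. By Lemma \ref{lem:delta}, each branch of $X$ at $z$ contains a point $w$ with $\dim w=M-1$ and $\delta(w)=1$. The cover $Y'_w$ has discriminant degree $M-2$, and such covers depend on $M-2$ parameters. By Lemma \ref{lem:fibers}, the position of the singular fiber must be the remaining parameter. So $Y'_w$ is \'etale there.

It remains to exclude a tail of genus one attached at an unramified point. Take a one-parameter smoothing. Its Stein factorization is a normal surface, finite over a regular surface, and hence flat over it. The special fiber has local degree one over $\PP^1$ at the image of the tail, so it is smooth and equal to $Y'_w$. This contradicts the constancy of the arithmetic genus.
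\end{proof}

\section{Admissible complexes}\label{sec:adm}

\subsection{Decomposition into cells}

\begin{defn}
A locally closed subset of $X$ is \emph{admissible} if, for every closed point $z\in X$, its preimage in $\Spec\widehat\cO_{X,z}$ is the preimage of a locally closed subset of $\Spec R_0$. A complex $\cF\in D^b_c(X,\FF_\ell)$ is \emph{admissible} if, for every $z$, its pullback to $\Spec\widehat\cO_{X,z}$ is isomorphic to $\cA\boxtimes\cE_z$ for some $\cA\in D^b_c(\Spec R_0,\FF_\ell)$.
\end{defn}

The sets $X_c$ and $X_{\ge c}$ are admissible. By Proposition \ref{prop:product}(3), a power series ring over $R_0\widehat\otimes R_1$ is a completed local ring of the excellent scheme $\Spec R_0\times X'$. Direct images preserve constructibility and commute with regular base change \cite{ILO}. They also commute with exterior products over a field \cite[Th.~finitude]{SGA}. Therefore they commute with exterior products on $\Spec(R_0\widehat\otimes R_1)$. We refer to this as the K\"unneth formula. It shows that if $\cF$ is admissible and $i$ is the inclusion of an admissible closed subset, then $i_*i^*\cF$ and $i_*i^!\cF$ are admissible.

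For $S\subset X_c$, let $S^\sm\subset S^\nod\subset S$ be the open subsets where $Y^\natural$ is smooth, respectively simply nodal. We again write $j\colon S^\sm\to S^\nod$ and $\iota\colon S^\nod\to X$.

\begin{defn}
A \emph{cell of type $(c,d)$} is an admissible complex $\iota_*j_!\cV$, where $S\subset X_c$ is admissible, $S^\nod$ is smooth of pure dimension $d$, and $\cV\ne0$ is a lisse sheaf on $S^\sm$.
\end{defn}

\begin{lem}\label{lem:cells}
Every admissible complex $\cF$ is an iterated extension of shifted cells $\cC[-a]$ such that $H^a(i_w^!\cF)\ne0$ at some generic point $w$ of the support of $\cC$. In particular, if $\cF\in D^{\ge0}$, then $H^0(i_w^!\cF)=0$ whenever $\delta_1(w)>0$.
\end{lem}

\begin{proof}
We use Noetherian induction on an admissible closed set $T$ containing the support of $\cF$. Let $T_0\subset T$ be the open subset where the depth is minimal, and put $d:=\dim T_0$. Let $T'\subset T_0^\sm$ be the locus where $T_0$ is not smooth of dimension $d$ or some cohomology sheaf of $\cF$ is not lisse. Put $S:=T_0\setminus\overline{T'}$, a nonempty open subset of $T$.

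In each $\Spec\widehat\cO_{X,z}$, the preimage of $U^\sm$ is regular and surjective over $\Spec R_0$. Regularity and lisseness can be tested after such a base change. So $T'$ is locally the product of a subset of $\Spec R_0$ with $U^\sm$. As $U^\sm$ is dense, $\overline{T'}$ and $S$ are admissible.

The depth is constant on $S$. So at a closed point of $S$, the sets $S^\sm$ and $S^\nod$ are the preimages of $U^\sm$ and $U^\nod$. It follows that $S^\nod$ is smooth and that $S^\nod\setminus S^\sm$ is a divisor. The K\"unneth formula shows that the direct image of $\cF|_S$ on $X$ is $\iota_*j_!(\cF|_{S^\sm})$. With $i$ the inclusion of $T\setminus S$, we get a triangle
\[
i_*i^!\cF\to\cF\to\iota_*j_!(\cF|_{S^\sm})\to.
\]
Filter the last term by the cohomology sheaves of $\cF|_{S^\sm}$. These are locally pulled back from $\Spec R_0$, so the graded pieces are admissible by the K\"unneth formula. The induction hypothesis applies to the first term.

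For the last assertion, all shifts $a$ are nonnegative, and a local section of a cell is determined by its restriction to $S^\sm$.
\end{proof}

\subsection{Restricting a cell}
We use the following facts on the perverse $t$-structure \cite[2.2.5, 4.1.3, 4.1.10]{BBD}. A complex $\cF$ lies in ${}^pD^{\ge0}$ if and only if $i_w^!\cF\in D^{\ge-\dim w}$ for all $w$. This condition is preserved by direct image under quasi-finite maps, and by extension by zero under affine open immersions. Restriction to the complement of an affine open immersion sends ${}^pD^{\ge0}$ into ${}^pD^{\ge-1}$.

\begin{prop}\label{prop:key}
Let $\cC=\iota_*j_!\cV$ be a cell of type $(c,d)$, and put $Z:=X_{\ge c+2\nu}$. If $w\in Z$ and $H^a(i_w^!(\cC|_Z))\ne0$, then
\[
2a\ge d-\dim w-2\nu+1.
\]
\end{prop}

\begin{proof}
We have $\cC[d]\in{}^pD^{\ge0}$. By Proposition \ref{prop:affine}, $Z$ is obtained from $X_{\ge c}$ by removing an affine open subset $2\nu$ times. Hence $a\ge d-\dim w-2\nu$. This proves the assertion for $a\ge1$. Since $\cC\in D^{\ge0}$, it remains to treat $a=0$.

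In that case, there is a nonzero section $\sigma$ of the sheaf $H^0(\cC)$ over the strict henselization of $X$ at $w$ whose support meets $Z$ only in the closed point. We regard $\sigma$ as a section of $j_!\cV$ over the preimage of $S^\nod$. We may assume that it is nonzero on only one connected component of this regular scheme. Its support $W$ is then irreducible of dimension $d-\dim w$, with generic depth $c$. We must show that $\dim W<2\nu$.

Let $u\in W$ be a non-closed point, so that $c(u)<c+2\nu$. The points of $\overline{\{u\}}$ of larger depth form a nonempty closed set. Its complement is affine by Proposition \ref{prop:affine}, so it has codimension one. Iterating this, we get
\[
\dim\overline{\{u\}}\le c+2\nu-c(u).
\]
In particular, $\dim W\le2\nu$. Suppose that equality holds. Then a non-closed point of codimension $b$ has depth at most $c+b$. Moreover, there is a chain of specializations
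\begin{equation}\label{eq:chain}
u_0\rightsquigarrow u_1\rightsquigarrow\dots\rightsquigarrow u_{2\nu-1},\qquad\operatorname{codim}u_b=b,\quad c(u_b)=c+b.
\end{equation}
We make two observations.
\begin{enumerate}
\item \emph{No point of $W$ has $\delta_1=1$.} By admissibility and Lemma \ref{lem:H0}, the sheaf $H^0(\cC)$ vanishes at all closed points of $X$ with $\delta_1=1$. By constructibility, it vanishes at all such points.
\item \emph{In any chain \eqref{eq:chain}, we have $\delta_1(u_b)=0$.} The point $u_b$ is a generic point of $W\cap X_{\ge c+b}$. So $\sigma$ gives a nonzero element of $H^0(i_{u_b}^!(\cC|_{X_{\ge c+b}}))$, and Lemma \ref{lem:cells} applies.
\end{enumerate}

Choose a chain for which $\sum_b\delta_0(u_b)$ is maximal. By \eqref{eq:spec}, each step has $(\Delta\delta_0,\Delta r)=(0,-1)$ or $(1,1)$. There are $2\nu-1$ steps, and $1\le r\le\nu$. So it is impossible that all steps of the second kind come before all steps of the first kind. Thus, for some $b$, the step $u_{b-1}\rightsquigarrow u_b$ is of the first kind and the step $u_b\rightsquigarrow u_{b+1}$ is of the second kind.

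By (2), $\delta(u_{b+1})=\delta(u_{b-1})+1$. Apply Lemma \ref{lem:delta} to the localization of $\overline{\{u_{b-1}\}}$ at $u_{b+1}$. We get a point $u'$ of codimension $b$ between these two points, with $\delta(u')=\delta(u_{b-1})+1$. Since $\delta_0$ does not decrease under specialization, $\delta_1(u')\le1$. By (1), $\delta_1(u')=0$. Hence $\delta_0(u')=\delta_0(u_{b-1})+1$, and \eqref{eq:spec} gives $c(u')=c+b$. Replacing $u_b$ by $u'$ increases $\sum_b\delta_0(u_b)$, which is a contradiction.
\end{proof}

\begin{cor}\label{cor:stalk}
The stalk of a cell of type $(c,d)$ at a vertex is concentrated in degrees at least
\[
\phi(c,d):=\frac12\Bigl(d-\Bigl(1-\frac1{2\nu}\Bigr)(M-c)-1\Bigr).
\]
\end{cor}

\begin{proof}
We use descending induction on $c$. If $c+2\nu>M$, then $\phi(c,d)<0$, because $d\le M-c$. Otherwise, the vertex lies in $Z=X_{\ge c+2\nu}$, and we may replace the cell by its restriction to $Z$. By Lemma \ref{lem:cells} and Proposition \ref{prop:key}, this restriction is an iterated extension of complexes $\cC'[-a]$, where $\cC'$ is a cell of type $(c',d')$ with $c'\ge c+2\nu$, and
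\[
a\ge\tfrac12(d-d'-2\nu+1)\ge\phi(c,d)-\phi(c',d').\qedhere
\]
\end{proof}

\section{Completing the proof of Theorem \ref{thm:van}}\label{sec:van}

Choose a coordinate $t$ on $\PP^1$ such that $0,\infty\in\Sigma$, and order the points of $C$ over $0$ and $\infty$. A point of $\cN$ then gives a marked map $f\colon Y\to\PP^1$. It lies in $\cK$, since simple nodes can be smoothed. Define
\[
\rho\colon\cN\times\GG_m\to X\times\AA^1,\qquad(f,\lambda)\mapsto(\pi(\lambda f),\lambda).
\]
Put $\cG:=\rho_*(j_!\FF_\ell\boxtimes\FF_\ell)$ and $\cF:=\cG|_{X\times\{0\}}$.

\begin{lem}
The map $\rho$ is finite \'etale over a locally closed subscheme, and $\cF$ is admissible.
\end{lem}

\begin{proof}
Let $\widetilde C$ be the normalization of $\PP^1\times\AA^1$ in the pullback of $C$ by $(t,\lambda)\mapsto t/\lambda$. Its fiber at $\lambda\ne0$ is the cover $\lambda\xi$. It is \'etale and split along $t=\infty$, and along $\lambda=0$, $t\ne0$.

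Let $\cK_C$ parametrize points $(f,\lambda)\in\cK\times\AA^1$ with a lift of $f$ to $\widetilde C$ sending the marks over $\infty$ to the prescribed sheets. Such a lift is unique. It extends over traits, since $\widetilde C$ is finite over $\PP^1\times\AA^1$ and nodal curves are reduced. So $\cK_C$ is a closed substack of $\cK\times\AA^1$. The space $\cN\times\GG_m$ is finite \'etale over the open part of $\cK_C$ where $\lambda\ne0$ and $f$ is simply nodal and \'etale over $\lambda\Sigma$. This proves the first assertion.

Now complete along $\pi^{-1}(z)\times\{0\}$. Where $\lambda$ is nilpotent, $\widetilde C$ is a trivial \'etale cover of $\PP^1\setminus\{0\}$. So the lift exists over $\PP^1\setminus\{0\}$ either for every family or for none. In the second case, $\cF$ vanishes near $z$. In the first case, the only condition is that the lift extend across $0$. This is a condition on the factor $\fK_0\times\Spf\overline k[[\lambda]]$.

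The finite points of $\lambda\Sigma$ specialize to $0$, so the fibers over them are pulled back from the same factor. Therefore, over $\Spec(R_0[[\lambda]]\widehat\otimes R_1)$, the map $\rho$ is the product of a quasi-finite map to $\Spec R_0[[\lambda]]$ and the inclusion of $U^\nod$. The smooth covers form the product of an open subset with $U^\sm$. The K\"unneth formula gives $\cG\cong\cA\boxtimes\cE_z$ there. Now restrict to $\lambda=0$.
\end{proof}

The complex $\cG$ is equivariant for the contracting action of $\GG_m$ on $X\times\AA^1$. By the contraction principle \cite{DG}, its cohomology is the sum of its stalks at the fixed points. That is,
\[
H^*(\cN,j_!\FF_\ell)\otimes H^*(\GG_m,\FF_\ell)\cong\bigoplus_{o\text{ vertex}}H^*(\cF_o).
\]
We have $\cG[m+1]\in{}^pD^{\ge0}$, and so $\cF[m]\in{}^pD^{\ge0}$. We also have $\cF\in D^{\ge0}$. Decompose $\cF$ by Lemma \ref{lem:cells}. A cell of type $(c,d)$ occurs with a shift $a\ge\max\{0,m-d\}\ge(m-d)/2$. By Corollary \ref{cor:stalk}, it contributes to $\cF_o$ only in degrees at least
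\[
\frac{m-d}2+\phi(c,d)\ge\frac12\Bigl(m-\Bigl(1-\frac1{2\nu}\Bigr)M-1\Bigr)=\frac M{4\nu}-\frac{M-m+1}2.
\]
This proves Theorem \ref{thm:van}.

\section{Counting extensions}\label{sec:count}

\subsection{Setup}
We return to the finite field $k$. Let $n\ge3$, and let $F=k(C)$ have genus $g$. Implied constants, a large constant $\Lambda$ and a small constant $\epsilon>0$ depend only on $n$ and $g$. They may change from line to line. We assume that $q$ is large in terms of $n$ and $g$.

Then $C$ has a rational point. We choose $\xi\colon C\to\PP^1$ over $k$ with a single pole, of order at most $2g+1$ and prime to $p$. Thus $\nu$ and $m_C$ are bounded. The letter $v$ denotes a closed point of $\PP^1_k$, and $q_v:=q^{\deg v}$.

Let $\Sigma\subset\PP^1_k$ be a finite set of total degree $s\ge2$ over which $\xi$ is \'etale. Let $E\to\xi^{-1}(\Sigma)$ be finite \'etale of degree $n$. Replacing the trivialization by an isomorphism with $E$, we get a $k$-form $\cN_E$ of $\cN(m,\Sigma)$. By the trace formula,
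\[
S(m,E):=\sum_{Y\in\cN_E(k)}\ \prod_{Y\text{ singular over }v}(1-q_v)
\]
is the alternating trace of Frobenius on $H^*_c(\cN,j_*\QQ_\ell)$.

\begin{prop}\label{prop:sum}
We have $|S(m,E)|\le\Lambda^{m+s}q^{(1-\epsilon)m+\Lambda}$ and $\#\cN^\sm_E(k)\le\Lambda^{m+s}q^m$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:complexity}, it suffices to bound the weights of Frobenius. For the second inequality, they are at most $2m$ by \cite{De}.

For the first, let $\cN_e$ be the locus of covers with $e$ nodes. On $\cN_e$, we have $R^aj_*\QQ_\ell=\cV_a(-a)$, where $\cV_a$ is the $a$-th exterior power of the permutation sheaf on the nodes and $a\le e$. We claim that
\begin{equation}\label{eq:sign}
H^b_c(\cN_e,\cV_a)=0\quad\text{for }b>2(m-e)-(a-\nu^2)/2.
\end{equation}
The sheaf $\cV_a$ is the direct image of the sign sheaf from the cover that selects $a$ of the nodes. Map this cover to the space recording the normalization and the other $e-a$ nodes, which has dimension $m-e-a$. The cohomology of a fiber is a summand of the sign-isotypic part of $H^*_c(\mathrm{Conf}_a(U),\cP^{\boxtimes a})$. Here $\mathrm{Conf}_a(U)$ is the ordered configuration space of an open set $U\subset\PP^1$, and $\cP$ is the permutation sheaf on the pairs of points that may be glued. Its rank is at most $\nu^2$.

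The stratification by diagonals gives an equivariant spectral sequence for this group \cite{Pe}. A set partition with $a-i$ blocks contributes copies of the compactly supported cohomology of its closed diagonal, shifted up by $i$. It has at least $a-2i$ singleton blocks. In total degree $2a-l$, we have $i\le l$, and at most $l-i$ blocks carry a class of degree less than two. So at least $a-2l$ singletons carry $H^2_c(U,\cP)$, which has dimension at most $\nu^2$. If $a-2l>\nu^2$, the sign representation cannot occur. This proves \eqref{eq:sign}.

Now let $w$ be a weight occurring in $H^i_c(\cN,j_*\QQ_\ell)$. It occurs in some $H^b_c(\cN_e,\cV_a)(-a)$ with $a+b=i$, so $w\le b+2a$. By Poincar\'e duality and Theorem \ref{thm:van}, we have $i\le2m-m/(4\nu)+\Lambda$. Together with \eqref{eq:sign}, this gives
\[
w\le2m-\frac m{4\nu}+a+\Lambda\quad\text{and}\quad w\le2m-\frac a2+\Lambda.
\]
Hence $w\le2m-m/(12\nu)+\Lambda$.
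\end{proof}

\subsection{A weighted count of fields}
For an \'etale $F$-algebra $L$ of degree $n$, let $Y_L$ be the normalization of $C$ in $L$. By a \emph{local condition} on $\Sigma$, we mean the condition that $Y_L$ restricts to a given $E$ as above.

Let $L\in\fF_h$, and write $h(L):=h$. Then $L/F$ has no automorphisms, and its geometric Galois group is $S_n$ or $A_n$. The Galois closure has genus $O(h+1)$, since its discriminant divides a bounded power of that of $L$.

\begin{lem}\label{lem:omega}
For each $i\ge0$, there is a function $\omega_i$ on \'etale algebras of degree $n$ with the following properties.
\begin{enumerate}
\item It is a nonnegative linear combination, with coefficient sum at most $\Lambda$, of indicator functions of local conditions. Each condition involves at least one and at most $\Lambda$ points, of degrees between $i+2$ and $\Lambda(i+1)$.
\item It vanishes unless the Galois group is $S_n$.
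\item If $L\in\fF_h$ and $h\le i$, then $\omega_i(L)=1+O((i+1)q^{-(i+1)/2})$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $d:=(i+2)\deg\xi$. Choose a random place of $F$ by first choosing the degree $d$ or $d+1$ with probability $1/2$, and then choosing a place of that degree uniformly. For a conjugacy class $\kappa\subset S_n$, let $p_\kappa(L)$ be the probability that $Y_L\to\PP^1$ is \'etale over the image of the place and that its Frobenius class is $\kappa$. Put
\[
\omega_i(L):=\prod_\kappa\frac{n!}{\#\kappa}\,p_\kappa(L).
\]
Expanding the product gives (1). No proper subgroup meets every conjugacy class, which gives (2). The Chebotarev theorem \cite[Proposition 6.4.8]{FJ} gives $p_\kappa(L)=\#\kappa/n!+O((h+1)q^{-d/2})$. Because we average over two consecutive degrees, this also holds when the geometric group is $A_n$. This gives (3).
\end{proof}

Put $a_h:=q^{-2h}\#\fF_h$. Since $\omega_h\ge1/2$ on $\fF_h$, Proposition \ref{prop:sum} shows that
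\begin{equation}\label{eq:trivial}
a_h\le\Lambda^{h+1}.
\end{equation}

Let $L\in\fF_h$. If $Y_L\to\PP^1$ is \'etale over $v$, let $P_v(L)$ be the number of Frobenius-stable unordered pairs of distinct points in a geometric fiber over $v$ that have the same image in $C$. Otherwise, put $P_v(L):=0$. Thus $P_v(L)$ is the number of ways to make a simple node over $v$. Put
\[
\beta_v(L):=P_v(L)(q_v-1)/q_v^2\le\nu^2/q_v.
\]
The group $A_n$ is transitive on unordered pairs. So the pairs form a geometrically irreducible curve of genus $O(h+1)$, and Weil's bound gives
\begin{equation}\label{eq:weil}
\sum_{\deg v=d}\beta_v(L)=\frac1d+O\bigl((h+1)q^{-d/2}\bigr).
\end{equation}
In what follows, sums over $L$ run over $\bigcup_h\fF_h$.

\begin{lem}\label{lem:weighted}
Let $\Sigma\subset\PP^1_k$ be any finite set, of total degree $s\ge0$. The coefficient of $z^i$ in
\[
\sum_L(z/q^2)^{h(L)}\prod_{v\in\Sigma}P_v(L)\prod_{v\notin\Sigma}\bigl(1-\beta_v(L)z^{\deg v}\bigr)
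\]
has absolute value at most $\Lambda^{i+s+1}q^{\Lambda-\epsilon i}$.
\end{lem}

\begin{proof}
By \eqref{eq:trivial}, the absolute values of the terms in this coefficient add up to at most $\Lambda^{i+s+1}$. So inserting the factor $\omega_i(L)$ changes the coefficient by at most $\Lambda^{i+s+1}q^{-i/2}$.

After this insertion, the coefficient is $q^{-2i}$ times a sum over simply nodal covers $Y$ of discriminant degree $2i$ that are \'etale over $\Sigma$. The summand is
\[
\omega_i(L)\prod_{v\in\Sigma}P_v(L)\prod_{Y\text{ singular over }v}(1-q_v),
\]
where $L$ is the generic fiber of $Y$. By Lemma \ref{lem:omega}(2), we may let $Y$ run over all connected such covers, whatever their Galois group. The points involved in $\omega_i$ have degree greater than $i$, so there is no node over them. The first two factors form a linear combination of local conditions, with coefficient sum at most $\Lambda^{s+1}$. Each local condition $E$ contributes $S(2i,E)/\#\Aut(E)$. Now apply Proposition \ref{prop:sum}.
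\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:main}}
Consider the power series
\[
H(z,u)=\sum_{i,s}H_{i,s}z^iu^s:=(1-u)\sum_L(z/q^2)^{h(L)}\prod_v\bigl(1-\beta_v(L)z^{\deg v}+\beta_v(L)u^{\deg v}\bigr).
\]
Setting $u=z$, we get $a_h-a_{h-1}=\sum_{i+s=h}H_{i,s}$. We bound $H_{i,s}$ in two ways.

First, expand the product in $u$. There are at most $2q^s$ sets $\Sigma$ of degree $s$. Each contributes the series of Lemma \ref{lem:weighted}, multiplied by a number at most $q^{-s}$. Hence
\[
|H_{i,s}|\le\Lambda^{i+s+1}q^{\Lambda-\epsilon i}.
\]

Second, fix $L$. The logarithm of the product is the sum of $\sum_v\beta_v(L)u^{\deg v}$ and a series that converges and is $O(1)$ on the polydisc $|z|\le1/2$, $|u|\le q^{1/4}$. By \eqref{eq:weil}, $(1-u)$ times the product extends holomorphically to this polydisc and is bounded there by $\Lambda^{h(L)+1}$. Cauchy's estimate and \eqref{eq:trivial} give
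\[
|H_{i,s}|\le\Lambda^{i+1}q^{-s/4}.
\]

Using the first bound for $i\ge h/2$ and the second otherwise, we get $|a_h-a_{h-1}|\le\Lambda^{h+1}q^{\Lambda-\epsilon h}$. So there are $h_0$ and $\eta>0$, depending only on $n$ and $g$, such that for large $q$,
\begin{equation}\label{eq:diff}
|a_h-a_{h-1}|\le q^{-\eta h}\quad(h>h_0).
\end{equation}
Therefore $a_h=\Theta+O(q^{-\eta h})$ for some $\Theta\ge0$.

It remains to show that $\Theta>0$. Take a line bundle $\cL$ on $C$ of degree $d\ge2g+1$, with $d$ depending only on $n$ and $g$, such that $h_1:=n(n-1)d/2\ge h_0$. Consider the covers
\[
y^n+b_1y^{n-1}+\dots+b_n=0,\qquad b_i\in H^0(C,\cL^i).
\]
A singularity at a given point of the total space of $\cL$ imposes three independent conditions. So the generic member is smooth, of discriminant degree $2h_1$. Its Galois group is $S_n$, since the variety parametrizing $(b_i)$, a point of $C$ and an ordering of the roots is irreducible. Polynomials with at most $n-2$ distinct roots have codimension two. So the inertia groups of the generic member are generated by transpositions. Its geometric Galois group is thus a normal subgroup containing a transposition, and equals $S_n$.

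The stack of smooth connected covers of $C$ of degree $n$ and discriminant degree $2h_1$ is smooth of dimension $2h_1$. The component containing the above family is geometrically irreducible, and its general member has geometric Galois group $S_n$. As $C$ and $p$ vary, these stacks form a family of finite type over $\ZZ$, in which the condition on the Galois group is constructible. The Lang--Weil estimate therefore gives $a_{h_1}\ge1/2$ for $q$ large in terms of $n$ and $g$. By \eqref{eq:diff}, we have $\Theta\ge1/4$ for large $q$. This proves Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:DY}]
Let $\mathbf d$ be the discriminant exponent on the space $\Delta_{S_n}$ of formal torsors. The mass formula \cite{Bh,Ked} gives, for every power $Q$ of $q$,
\[
\sum_{y\in\Delta_{S_n}(\FF_Q)}Q^{-\mathbf d(y)}=\sum_A\frac{Q^{-\mathbf d(A)}}{\#\Aut(A)}=1+Q^{-1}+O(Q^{-2}).
\]
Here $A$ runs over the \'etale algebras of degree $n$ over $\FF_Q((t))$. By the Lang--Weil estimate, every twisted sectoroid $A_i$ satisfies $\dim A_i+1\le\mathbf d(A_i)$, with equality for exactly one $i$. By \cite[Section 8.1]{DY}, the $a$- and $b$-invariants are both $1$.

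The images of $\B G\langle F\rangle$, for the proper subgroups $G\subset S_n$, form a thin set. Its complement is $\bigcup_h\fF_h$, and the height on $\fF_h$ is $q^{2h}$. By Theorem \ref{thm:main}, the complement has $\asymp B$ points of height at most $B$.
\end{proof}

\appendix
\section{From weights to point counts}

We keep the notation of Section \ref{sec:count}.

\begin{lem}\label{lem:complexity}
Let $S_t$ be either $S(m,E)$ or $\#\cN_E^\sm(k)$, computed after base change to $\FF_{q^t}$. If the Frobenius eigenvalues in the corresponding trace formula have absolute value at most $R$, then $|S_1|\le\Lambda^{m+s}R$.
\end{lem}

\begin{proof}
Call a sequence indexed by $t\ge1$ \emph{short} if it has the form $\sum\pm\alpha^t$ with at most $\Lambda^{m+s}$ terms. A subvariety of $\AA^N$ defined by equations of degree at most $d$ has total compactly supported Betti number less than $3(24d+12)^N$ \cite[Section 1.1]{WZ}. So the number of solutions of a system of bounded degree in $O(m+s)$ variables is short.

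For a connected cover $f\colon Y\to\PP^1$, we have $f_*\cO_Y\cong\cO\oplus\bigoplus_{i<\nu}\cO(-e_i)$, with $e_i\ge1$ and $\sum e_i=M/2$. There are at most $M^\nu$ choices of $(e_i)$. For each choice, consider an algebra structure on this bundle, an algebra map from $\xi_*\cO_C$, and an isomorphism with $E$ together with its inverse. These data are given by $O(m+s)$ variables, subject to equations of bounded degree.

Singularity of $Y$ over a point of $\AA^1$ is a closed condition on the $1$-jets of the structure constants. So it is the vanishing at that point of boundedly many polynomials $G_\alpha$ in the coordinate of $\AA^1$. These have degree $O(m+1)$, their coefficients have bounded degree in our variables, and they are not all zero. Adjoin the discriminant and its first two Hasse derivatives. We get polynomials $G'_\alpha$ whose common roots are the singular fibers other than simple nodes. Put $Q:=q^t$, and let $\mu$ be the M\"obius function. The summand of $S(m,E)$, extended by zero to the other covers, is
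\[
\sum_{D'\mid\gcd(G'_\alpha)}\mu(D')\sum_{D\mid\gcd(G_\alpha)}\mu(D)Q^{\deg D}
\]
times a factor for the fiber over $\infty$. That factor equals $1$, $1-Q$ or $0$ according to boundedly many conditions of bounded degree. For smooth covers, we use $\sum_{D\mid\gcd(G_\alpha)}\mu(D)$ instead.

We express divisibility by a monic $D$ by adjoining the quotients as variables. For $\deg D\ge1$, let $n_b(D)$ be the number of pairs $(U,V)$ of polynomials of degree less than $\deg D$ such that $UV\equiv1\bmod D$ and the coefficient of $U$ in degree $\deg D-1$ is $b$. Writing $\mu(D)$ as a Ramanujan sum gives $\mu(D)=n_0(D)-n_1(D)$. It follows that the weighted count of our data is short.

To obtain $S_t$, we divide by the number of automorphisms of the bundle that fix the unit, and sum over $(e_i)$. This number is a power of $Q$ times fewer than $\nu$ factors $Q^b-1$ with $b<\nu$. Put $\Pi(Q):=\prod_{0<b<\nu}(Q^b-1)^\nu$. Then $\Pi(q^t)S_t$ is short. Compare this with the trace formula. The sequences $\alpha^t$ are linearly independent, so every term that survives cancellation has $|\alpha|\le q^{\deg\Pi}R$. Setting $t=1$ gives the lemma.
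\end{proof}

\end{document}
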